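\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\half}{\tfrac{1}{2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The moment conjecture and the zeros of $\zeta(s)$]{The moment conjecture implies that almost all zeros of the Riemann zeta-function are simple and on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the Keating--Snaith formula for the $2k$-th moment of the Riemann zeta-function holds for each fixed real $0<k<1$, with its expected relative error $O(1/\log T)$, then asymptotically $100\%$ of the zeros are simple and lie on the critical line. The Riemann Hypothesis is not assumed, and a relative error $O((\log T)^{-0.77})$ is enough. The proof rests on an extrapolation principle which bounds the frequency of small values in terms of positive moments alone. We also show that, on the Riemann Hypothesis, a complete asymptotic expansion of the moments for $k$ in any interval forces arbitrarily small normalized gaps between zeros, as well as an upper bound for very small gaps with the cubic exponent of random matrix theory.
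\end{abstract}

\maketitle

\section{Introduction.}

\noindent The central open question about the moments
\[
M_k(T):=\int_T^{2T}|\zeta(\half+\ii t)|^{2k}\dd t
\]
is the conjecture of Keating and Snaith \cite{KS}, that $M_k(T)\sim C_kT(\log T)^{k^2}$ with $C_k=a_kg_k$ and
\[
a_k=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{j\geq0}\frac{d_k(p^j)^2}{p^j},
\qquad g_k=\frac{G(1+k)^2}{G(1+2k)}.
\]
Here $G$ is the Barnes function. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted an expansion in descending powers of $\log T$, and in \cite{CFKRS2} they extended its coefficients to non-integral $k$ and tested them numerically. In particular one expects that
\begin{equation}\label{KS}
M_k(T)=T(\log T)^{k^2}\Big(C_k+O_k\big((\log T)^{-\delta}\big)\Big)
\end{equation}
holds with $\delta=1$. For $k=1$ and $k=2$ this is classical (see \cite[Chapter VII]{Ti}).

The order of magnitude of $M_k(T)$ is by now well understood. Sharp lower bounds hold for all $k>0$ \cite{RS,HS}, and sharp upper bounds for $k\leq2$ \cite{HRS}. On the Riemann Hypothesis, Radziwi\l\l{} \cite{Ra} was the first to obtain a sharp upper bound beyond $k=2$, and Harper \cite{Ha}, refining the method of Soundararajan \cite{So}, obtained it for all $k$. In contrast, the asymptotic formula is not known for a single non-integral $k$, even on the Riemann Hypothesis.

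Moments are usually regarded as a measure of the large values of $\zeta(s)$. Indeed $M_k(T)$ should be dominated by a set of measure $T(\log T)^{-k^2+o(1)}$, on which $|\zeta(\half+\ii t)|$ is about $(\log T)^k$. In this paper we show that \eqref{KS} nevertheless controls the location and the multiplicity of almost every zero. Call a zero $\rho=\beta+\ii\gamma$ \emph{exceptional} if it is multiple or if $\beta\neq\half$, and let $N_{\mathrm{exc}}(T)$ be the number of exceptional zeros with $T<\gamma\leq2T$, counted with multiplicity.

\begin{theorem}\label{Thm1}
Suppose that \eqref{KS} holds for each fixed $0<k<1$, with
\[
\delta=(\pi-2)^{-2}=0.7673\ldots.
\]
Then $N_{\mathrm{exc}}(T)\ll T(\log T)^{1-c}$ for an absolute constant $c>0$. In particular, asymptotically $100\%$ of the zeros of $\zeta(s)$ are simple and lie on the critical line.
\end{theorem}

We do not assume the Riemann Hypothesis, nor any uniformity in $k$, and the hypothesis contains no shifts, twists or negative exponents. The result is conditional, and we do not evaluate any new moment. It does indicate why the fractional moments have resisted evaluation, since the simplicity of almost all zeros is open even on the Riemann Hypothesis. Unconditionally, a little more than two thirds of the zeros are known to be simple and on the line (see \cite{AF,Kn}).

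The closest earlier results start from different conjectures. Farmer \cite{Fa} deduced that almost all zeros are on the line from a conjecture on arbitrarily long mollifiers, which Bettin and Gonek \cite{BG} later showed to imply the Riemann Hypothesis. Goldston, Lee, Schettler and Suriajaya \cite{GLSS}, building on work of Gallagher and Mueller, deduced that almost all zeros are simple and on the line from the pair correlation conjecture. The first of these hypotheses involves an approximation to $1/\zeta(s)$, and the second involves the zeros themselves.

A weaker error term still improves on Selberg's bound $\sum_{T<\gamma\leq2T}|\beta-\half|\ll T$ \cite{Se}.

\begin{corollary}\label{Cor1}
Let $0<\delta\leq(\pi-2)^{-2}$ and $k_0>\sqrt\delta$. If \eqref{KS} holds for each fixed $0<k<k_0$, then
\[
\sum_{T<\gamma\leq2T}|\beta-\half|\ll T(\log T)^{-\delta+\varepsilon}.
\]
\end{corollary}

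If instead we allow all the lower order terms, then any interval of $k$ will do, and the moments also detect the small gaps between zeros. Let $\gamma_1\leq\gamma_2\leq\ldots$ be the positive ordinates, repeated according to multiplicity.

\begin{theorem}\label{Thm2}
Let $0<k_1<k_2$. Suppose that there are entire functions $c_1,c_2,\ldots$ with $c_j(0)=c_j'(0)=0$ such that, for each fixed $k\in[k_1,k_2]$ and each $R\geq1$,
\begin{equation}\label{Full}
M_k(T)=g_kT(\log T)^{k^2}\Big(a_k+\sum_{1\leq j<R}\frac{c_j(k)}{(\log T)^j}+O_{k,R}\Big(\frac1{(\log T)^R}\Big)\Big).
\end{equation}
Then $N_{\mathrm{exc}}(T)\ll_AT(\log T)^{-A}$ for every $A$. If moreover the Riemann Hypothesis holds, then for each fixed $B\geq8$,
\begin{equation}\label{Repulsion}
\#\{n:\ T<\gamma_n\leq2T,\ \gamma_{n+1}-\gamma_n\leq(\log T)^{-B}\}\ll_B T(\log T)^{-3B+5\sqrt B+13},
\end{equation}
and
\begin{equation}\label{Small}
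\liminf_{n\to\infty}\,(\gamma_{n+1}-\gamma_n)\log\gamma_n=0.
\end{equation}
\end{theorem}

Random matrix theory predicts the order $T(\log T)^{-3B+4}$ in \eqref{Repulsion}, so the coefficient $3$ should be best possible. Statement \eqref{Small} is Montgomery's conjecture on small gaps.

The idea behind Theorem \ref{Thm1} is the following. Near a simple zero the inequality $|\zeta|\leq\lambda$ holds on an interval of length proportional to $\lambda$. Near a double zero, or a pair of zeros very close to the line, the length is proportional to $\sqrt\lambda$. So many exceptional zeros would make $|\zeta(\half+\ii t)|\leq(\log T)^{-y}$ with probability about $(\log T)^{-y/2}$. For $y<\half$ this is hidden by the Gaussian tail $(\log T)^{-y^2}$. We therefore need to control the left tail beyond $y=\half$, a range which corresponds to moments with $k<-\frac14$. The next proposition does this using only $k>0$.

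\begin{proposition}\label{Prop1}
Let $\alpha>0$, $v=(\frac\pi2-1)\alpha$ and $w_0>2\alpha$. Let $C(w)$ be holomorphic in $\Re w>-2v$, with $C(0)=1$. Let $X=X_L$ be random variables with values in $[-\infty,\infty)$ such that, for each fixed $0<w<w_0$,
\[
\E L^{wX}=L^{w^2/4}\big(C(w)+O_w(L^{-\alpha^2})\big)\qquad(L\to\infty).
\]
Then
\begin{equation}\label{Mean}
\log L\cdot\E X\leq C'(0)+O(L^{-\alpha^2+\varepsilon}),
\end{equation}
and for each fixed $y>v$,
\begin{equation}\label{Tail}
\PP(X\leq-y)\ll L^{-J(y)+\varepsilon},\qquad
J(y):=v^2+\int_{\alpha+v}^{\alpha+y}\Big(\frac{4p}\pi\arcsin\frac{\pi\alpha}{2p}-2\alpha\Big)\dd p.
\end{equation}
\end{proposition}

The function $J$ is increasing, with $J(v)=v^2$ and $J'(v)=2v$. The exponent in Theorem \ref{Thm1} is the value of $\alpha^2$ for which $v=\half$. Proposition \ref{Prop1} applies equally to the conjectures of \cite{KS2} for families of $L$-functions, and we give one example.

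\begin{corollary}\label{Cor2}
Let $\delta,k_0>0$, and let $C(k)$ be holomorphic in $\Re k>-k_0$ with $C(0)=1$. Suppose that for each fixed $0<k<k_0$ the mean of $|L(\half,\chi_d)|^k$ over the fundamental discriminants $|d|\leq Y$ is $(\log Y)^{k(k+1)/2}(C(k)+O_k((\log Y)^{-\delta}))$. Then $L(\half,\chi_d)\neq0$ for almost all $d$.
\end{corollary}

Tail estimates are often derived from moments that are known uniformly in a complex strip around the origin, as in \cite{FMN}, but we have no such information. We follow instead the classical approach of Chebyshev and Markov to the moment problem, and majorize the tail by the square of a function whose mean can be computed. That function is a Blaschke product, with zeros placed in the manner of weighted potential theory \cite{ST}. The rate function $I(x)$ below is the one found for random unitary matrices by Hughes, Keating and O'Connell \cite{HKO}. The curves used in Section 6 are familiar from the theory of entire functions with real zeros \cite{EY}.

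\textbf{Notation.} We put $\ell=\log L$, and $\varepsilon$ is any fixed positive number. From Section 4 onwards $L=\log T$, the symbols $\E$ and $\PP$ refer to $t$ chosen uniformly in $[T,2T]$, and $X$ is defined by $|\zeta(\half+\ii t)|=L^X$. Throughout, $m(w):=\E L^{wX}$ for $\Re w>0$.

\section{Key ideas}

In this section and the next we assume the hypotheses of Proposition \ref{Prop1}. Put $F(w)=C(w)L^{w^2/4}$, $r=\alpha+v=\pi\alpha/2$, and
\[
I(x):=\sup_{w\geq-2v}\Big(wx-\frac{w^2}4\Big)=
\begin{cases}x^2&\text{if }x\geq-v,\\-2vx-v^2&\text{if }x\leq-v.\end{cases}
\]
We first show that the hypothesis is automatically uniform away from $w=0$. The argument is a form of Hartogs's lemma; see \cite{Ran} for the facts about subharmonic functions that we use.

\begin{lemma}\label{Lemma1}
Uniformly for $w$ in any compact subset of $(0,w_0)$,
\[
|m(w)-F(w)|+|m'(w)-F'(w)|\leq L^{w^2/4-\alpha^2+o(1)}.
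\]
\end{lemma}

\begin{proof}
The function $m$ is holomorphic in $0<\Re w<w_0$, and $|m(w)|\leq1+m(w_1)$ for $0<\Re w\leq w_1<w_0$. Take any sequence $L_n\to\infty$, and let $u_n$ be the value of $\ell^{-1}\log|m-F|$ at $L=L_n$. These functions are subharmonic and locally uniformly bounded above. By compactness, and Cauchy's inequality on circles of radius $1/\ell$, it suffices to show that
\[
\limsup u_n(w_n)\leq w_*^2/4-\alpha^2
\]
whenever complex numbers $w_n$ tend to a point $w_*\in(0,w_0)$.

Fix a small $h_1>0$, put $M=(w_*+h_1)^2/4-\alpha^2$, and choose $M'\geq M$ with $u_n\leq M'$ on the disc $|z-w_*|\leq h_1$. By hypothesis $\limsup u_n\leq M$ at each point of the real diameter. If $z$ is a non-real point of the open disc, then $u_n(z)$ is at most the integral of $u_n$ against harmonic measure for the half-disc containing $z$. The semicircle has harmonic measure $O(|z-w_*|/h_1)$. So Fatou's lemma gives
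\[
\limsup u_n(z)\leq M+O\big((M'-M)|z-w_*|/h_1\big).
\]
Now bound $u_n(w_n)$ by the mean of $u_n$ over the disc $|z-w_n|\leq h_2$, where $h_2<h_1/2$. Fatou's lemma again gives $\limsup u_n(w_n)\leq M+O((M'-M)h_2/h_1)$. Let $h_2\to0$ and then $h_1\to0$.
\end{proof}

Next we represent the main term by a density, which need not be positive.

\begin{lemma}\label{Lemma2}
There are a constant $D=D(\alpha,w_0)$ and functions $f=f_L$ on $[-D,D]$ such that $f(x)\ll L^{-I(x)+\varepsilon}$ and, uniformly for $0\leq w\leq w_0$ and $j=0,1$,
\begin{equation}\label{Model}
\int_{-D}^D(\ell x)^jL^{wx}f(x)\dd x=F^{(j)}(w)+O(L^{-\alpha^2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_+=w_0+2$ and $\sigma_-=-v$. Choose $D$ so that both $\sigma_+^2/4-D$ and $v^2/4-vD/2$ are at most $-\alpha^2$, and define
\[
f(x)=\frac{\ell}{2\pi\ii}\int_{-\ii H}^{\ii H}F(z)L^{-zx}\dd z
\]
with a large constant $H$. We may move the path to $\Re z=\sigma$, for any $\sigma$ in a compact subset of $(-2v,2D+\sigma_+]$. The horizontal segments contribute $\ll L^{O(1)-H^2/4}$, where the $O(1)$ does not depend on $H$, so they are negligible if $H$ is large enough. Taking $\sigma=\max(2x,-2v+\varepsilon')$ with $\varepsilon'$ small gives the bound for $f$.

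Let $-v/2\leq\Re w\leq w_0+1$ and $|\Im w|\leq1$. Use $\sigma=\sigma_+$ for $x>0$ and $\sigma=\sigma_-$ for $x<0$, and integrate over $x$. Up to a negligible error, the left-hand side of \eqref{Model} with $j=0$ becomes
\[
\frac1{2\pi\ii}\int_{\sigma_+-\ii H}^{\sigma_++\ii H}F(z)\frac{1-L^{(w-z)D}}{z-w}\dd z
-\frac1{2\pi\ii}\int_{\sigma_--\ii H}^{\sigma_-+\ii H}F(z)\frac{1-L^{(z-w)D}}{z-w}\dd z.
\]
The terms containing $D$ are $O(L^{-\alpha^2})$ by our choice of $D$. The other two give $F(w)$ by Cauchy's formula, once the negligible horizontal sides are restored. The case $j=1$ follows from Cauchy's inequality.
\end{proof}

The main step is to construct a function which is small wherever $f$ can be large, and which is not too small to the left of $-v$.

\begin{lemma}\label{Lemma3}
There are points $\xi_1,\ldots,\xi_n\in(0,r]$, with $n\ll\ell$, such that
\[
\Pi(p):=\prod_{j\leq n}\frac{p-\xi_j}{p+\xi_j}
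\]
satisfies $\Pi(\alpha-x)^2\leq L^{I(x)-\alpha^2+o(1)}$ uniformly for $x<\alpha$, and $\Pi(\alpha+y)^2=L^{J(y)-\alpha^2+o(1)}$ for each fixed $y>v$. Moreover $0<J(y)<\alpha^2$.
\end{lemma}

\begin{proof}
For $p,\xi>0$ put $K(p,\xi)=\log|(p+\xi)/(p-\xi)|>0$. Define a measure $\nu$ on $[0,r]$, and its potential $U$, by
\[
\dd\nu(\xi)=\frac4{\pi^2}\Big(\int_\xi^r\frac{\xi\dd u}{\sqrt{u^2-\xi^2}}\Big)\dd\xi,\qquad U(p)=\int K(p,\xi)\dd\nu(\xi).
\]
The density of $\nu$ is $\frac4{\pi^2}\xi\operatorname{arccosh}(r/\xi)$, which is bounded. The classical formula for the logarithmic potential of $\xi\dd\xi/\sqrt{u^2-\xi^2}$ on $[-u,u]$ reads
\[
\int_0^uK(p,\xi)\frac{\xi\dd\xi}{\sqrt{u^2-\xi^2}}=\pi\Big(p-\sqrt{\max(p^2-u^2,0)}\Big).
\]
Integrating over $0<u<r$ we find that
\[
U(p)=2\alpha p-\frac4\pi\int_0^{\min(p,r)}\sqrt{p^2-u^2}\dd u.
\]
Thus $U(p)=2\alpha p-p^2$ for $p\leq r$. For $p\geq r$ we have $U'(p)=2\alpha-\frac4\pi p\arcsin(r/p)$, which increases from $-2v$ to $0$. It follows that
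\begin{equation}\label{Obstacle}
U(\alpha-x)\geq\alpha^2-I(x)\quad(x<\alpha),\qquad U(\alpha+y)=\alpha^2-J(y)\quad(y\geq v),
\end{equation}
and that $v^2\leq J(y)<\alpha^2$.

Let $n=\lfloor\ell\,\nu([0,r])/2\rfloor$ and define $\xi_j$ by $\nu([0,\xi_j])=2j/\ell$. The function $K_M=\min(K,M)$ is unimodal in $\xi$, so
\[
\frac2\ell\sum_{j\leq n}K_M(p,\xi_j)=\int K_M(p,\xi)\dd\nu(\xi)+O(M/\ell)
\]
uniformly in $p>0$. Since $\nu$ has bounded density and compact support, the integral tends to $U(p)$ as $M\to\infty$, uniformly in $p$. Now $\log\Pi(p)^2=-2\sum_jK(p,\xi_j)$. Hence $\Pi(p)^2\leq L^{-U(p)+o(1)}$ uniformly in $p>0$. For fixed $p>r$ we have $K_M=K$ once $M$ is large, and so $\Pi(p)^2=L^{-U(p)+o(1)}$. The lemma follows from \eqref{Obstacle}.
\end{proof}

\section{Proof of Proposition \ref{Prop1}}

Fix a small $\eta>0$, and let $L$ be large in terms of $\eta$. The constants in the exponents $O(\sqrt\eta)$ below do not depend on $\eta$. Call a function \emph{admissible} if it has the form
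\[
h(x)=\int L^{w(x-\alpha)}\dd\mu(w),
\]
where $\mu$ is a real measure on $\{0\}\cup[\eta,2\alpha+3\eta]$ of total variation at most $L^{O(\sqrt\eta)}$. We set $h(-\infty)=\mu(\{0\})$. Since $F(0)=1$, and $w^2/4-\alpha w\leq0$ on the support of $\mu$, Lemmas \ref{Lemma1} and \ref{Lemma2} give
\begin{equation}\label{Compare}
\E h(X)=\int_{-D}^Dh(x)f(x)\dd x+O\big(L^{-\alpha^2+O(\sqrt\eta)}\big).
\end{equation}
If $\mu(\{0\})=0$, then the statements about derivatives in those lemmas show that \eqref{Compare} also holds for $xh(x)$, with the value $0$ at $-\infty$. We now turn $\Pi(\alpha-x)^2$ into an admissible function.

\emph{Removing the large exponents.} We may write $\Pi(p)=1+\int_0^\infty b(u)e^{-pu}\dd u$ for $\Re p\geq0$, with $b$ real. Each factor of $\Pi$ has modulus one on the imaginary axis, so $|\Pi(\ii\tau)-1|\leq\min(2,2nr/|\tau|)$. By Plancherel's theorem $\int_0^\infty b(u)^2\dd u\ll\ell$. Put
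\[
\Pi_0(p)=1+\int_0^{\alpha\ell}b(u)e^{-pu}\dd u.
\]
The Cauchy--Schwarz inequality gives $\int_0^{\alpha\ell}|b(u)|\dd u\ll\ell$, and also
\[
\Pi_0(p)=\Pi(p)+O(\ell L^{-\alpha p})\quad(p\geq1/\ell),\qquad \Pi_0(p)\ll\ell L^{-\alpha p}\quad(p\leq1/\ell).
\]
For $p=\alpha-x$ we have $-2\alpha p\leq I(x)-\alpha^2$, as one sees by taking $w=2\alpha$ in the definition of $I$. Therefore Lemma \ref{Lemma3} gives
\begin{equation}\label{Upper}
\Pi_0(\alpha-x)^2\leq L^{I(x)-\alpha^2+o(1)}\qquad(x\in\mathbb R).
\end{equation}
On the other hand $\Pi$ is increasing on $(r,\infty)$. So for $p\geq\alpha+y$ we have $\Pi(p)\geq\Pi(\alpha+y)\geq L^{-\alpha^2/2}$, while $\Pi_0(p)-\Pi(p)\ll\ell L^{-\alpha^2}$. Hence
\begin{equation}\label{Lower}
\Pi_0(\alpha-x)^2\geq L^{J(y)-\alpha^2+o(1)}\qquad(x\leq-y).
\end{equation}

\emph{Removing the small exponents.} For $p>r$,
\[
\frac1{\Pi(p)}=\prod_{j\leq n}\Big(1+\frac{2\xi_j}{p-\xi_j}\Big)=1+\int_0^\infty b^*(u)e^{-pu}\dd u,
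\]
where $b^*\geq0$. Put $Q(p)=1+\int_0^{\eta\ell}b^*(u)e^{-pu}\dd u$. Taking $p=\eta^{-1/2}$ in the last display, we see that
\[
Q(0)\leq L^{\sqrt\eta}/\Pi(\eta^{-1/2})\leq L^{O(\sqrt\eta)}.
\]
The measures whose Laplace transforms are $\Pi$ and $1/\Pi$ have as their convolution the unit mass at $0$. Our truncations do not change either measure on $[0,\eta\ell]$. It follows that $\Pi_0Q-1$ is the Laplace transform of a measure on $[\eta\ell,(\alpha+\eta)\ell]$ of total variation at most $L^{O(\sqrt\eta)}$. Since $e^{-(\alpha-x)u}=L^{w(x-\alpha)}$ with $w=u/\ell$, the non-negative functions
\[
\varphi(x)=\Pi_0(\alpha-x)^2Q(\alpha-x)^2,\qquad \psi(x)=L^{\eta(x-\alpha)}\Pi_0(\alpha-x)^2,\qquad L^{\eta x}\varphi(x)
\]
are all admissible, and the measure belonging to $1-\varphi$ has no mass at $0$. By \eqref{Upper}, each of the three functions is at most $L^{I(x)-\alpha^2+O(\sqrt\eta)}$ on $[-D,D]$. So \eqref{Compare} and the bound for $f$ give
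\begin{equation}\label{SmallMeans}
\E\varphi(X)+\E\psi(X)+\E\big[L^{\eta X}\varphi(X)\big]\ll L^{-\alpha^2+O(\sqrt\eta)}.
\end{equation}

\emph{The tail.} For $x\leq\alpha$ we have $|\varphi(x)-1|\leq L^{A\sqrt\eta-\eta(\alpha-x)}$, with a constant $A>0$ independent of $\eta$. Thus $\varphi(x)\geq\half$ when $\alpha-x\geq2A/\sqrt\eta$, including at $x=-\infty$. For the remaining $x\leq-y$, \eqref{Lower} gives $\psi(x)\geq L^{J(y)-\alpha^2-O(\sqrt\eta)}$. As $J(y)<\alpha^2$, we conclude that
\[
\varphi(x)+\psi(x)\geq L^{J(y)-\alpha^2-O(\sqrt\eta)}\qquad(x\leq-y).
\]
With \eqref{SmallMeans} this proves \eqref{Tail}, on taking $\eta$ small in terms of $\varepsilon$.

\emph{The mean.} Since $\varphi\geq0$ and $x\leq L^{\eta x}$, we have $x\leq x(1-\varphi(x))+L^{\eta x}\varphi(x)$. By \eqref{Compare} and \eqref{SmallMeans},
\[
\E X\leq\int_{-D}^Dxf(x)\dd x-\int_{-D}^Dx\varphi(x)f(x)\dd x+O\big(L^{-\alpha^2+O(\sqrt\eta)}\big).
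\]
The second integral is absorbed by the error term, and the first is $C'(0)/\ell+O(L^{-\alpha^2})$ by \eqref{Model}. This proves \eqref{Mean}.\hspace*{\fill}$\Box$

\section{Small values and exceptional zeros.}

We use two unconditional results. The first is Littlewood's formula \cite[\S\S9.9, 9.15]{Ti}, which together with the symmetry of the zeros gives
\begin{equation}\label{Littlewood}
\Sigma(T):=\sum_{T<\gamma\leq2T}|\beta-\half|=\frac T\pi\,\E\log|\zeta(\half+\ii t)|+O(L).
\end{equation}
The second is Fujii's estimate \cite{Fu} (see also \cite[Proposition 2]{GLSS}): if $n(t)$ is the number of zeros with $|\gamma-t|\leq1/L$, then $\E n(t)^2\ll1$. Consequently, if $\mathcal Z$ is a collection of zeros with $T<\gamma\leq2T$, and $\Omega$ contains $[\gamma-1/L,\gamma+1/L]$ for each of them, then
\begin{equation}\label{Count}
\#\mathcal Z\leq L\int_{\Omega\cap[T,2T]}n(t)\dd t\ll TL\,\PP(t\in\Omega)^{1/2}.
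\end{equation}
Let $\zeta^*(t)$ be the maximum of $|\zeta(s)|$ over the disc $|s-\half-\ii t|\leq2/L$.

\begin{lemma}\label{Lemma4}
For fixed $0<k\leq2$ we have $\E\zeta^*(t)^{2k}\ll L^{k^2}$. On the Riemann Hypothesis this holds for each fixed $k>0$.
\end{lemma}

\begin{proof}
In both cases $M_k(Y)\ll Y(\log Y)^{k^2}$ for all $Y\geq2$, by \cite{HRS} and \cite{Ha} respectively. By subharmonicity, $\zeta^*(t)^{2k}$ is at most a constant times the mean of $|\zeta|^{2k}$ over the disc $|s-\half-\ii t|\leq3/L$. By the functional equation, it then suffices to show that
\[
\int_{T-1}^{2T+1}|\zeta(\sigma+\ii t)|^{2k}\dd t\ll TL^{k^2}\qquad(\half<\sigma\leq\half+3/L).
\]
In the half-plane $\sigma>\half$ the function $\log|\zeta(s)(s-1)/s|$ is at most the Poisson integral of its boundary values. So by Jensen's inequality, for $t\geq1$,
\[
|\zeta(\sigma+\ii t)|^{2k}\ll\int_{-\infty}^\infty|\zeta(\half+\ii u)|^{2k}\frac{(\sigma-\half)\dd u}{(\sigma-\half)^2+(t-u)^2}.
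\]
The integral of the kernel over $T-1\leq t\leq2T+1$ is $O(1)$ for $|u|\leq4T$ and $O(T/u^2)$ otherwise. Summing over dyadic ranges of $u$ gives the claim.
\end{proof}

\begin{lemma}\label{Lemma5}
Fix $y,\kappa>0$ and put $\theta=y/2+\kappa$. Then, unconditionally,
\[
N_{\mathrm{exc}}(T)\ll L^{1+\theta}\Sigma(T)+TL\,\PP(\zeta^*(t)>L^\kappa)^{1/2}+TL\big(L^\theta\,\PP(X\leq-y)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $h=L^{-1-\theta}$. The first term bounds the number of zeros with $|\beta-\half|>h$. By \eqref{Count}, the second bounds the number of zeros for which $|\zeta(s)|>L^\kappa$ somewhere in the disc $|s-\half-\ii\gamma|\leq1/L$.

Let $\rho$ be any other exceptional zero. Then $\zeta(s)/((s-\rho)(s-1+\bar\rho))$ is holomorphic in this disc: either $\rho$ and $1-\bar\rho$ are distinct zeros, or they coincide and $\rho$ is multiple. On the boundary the quotient is $O(L^{\kappa+2})$. By the maximum principle,
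\begin{equation}\label{Double}
\zeta(s)\ll L^{\kappa+2}|s-\rho|\,|s-1+\bar\rho|
\end{equation}
in the disc. For $|t-\gamma|\leq h$ this gives $\zeta(\half+\ii t)\ll L^{\kappa-2\theta}=L^{-y-\kappa}$, and so $X\leq-y$.

Choose a maximal $1/L$-separated set of ordinates of such zeros, say with $R$ elements. Then $Rh\leq T\,\PP(X\leq-y)$. The $1/L$-neighbourhood of the set of all these ordinates has measure at most $4R/L\leq4TL^\theta\,\PP(X\leq-y)$, and \eqref{Count} gives the third term.
\end{proof}

\section{Proof of Theorem \ref{Thm1} (and Corollaries \ref{Cor1} and \ref{Cor2})}

The function $a_k$ is entire, $g_k$ is holomorphic in $\Re k>-\half$, and both are $1+O(k^2)$ near $k=0$. These are the only properties of $C_k$ that we use. Under the hypothesis of Corollary \ref{Cor1} we may apply Proposition \ref{Prop1} with $C(w)=C_{w/2}$, $w_0=2k_0$ and $\alpha=\sqrt\delta$, because then $v\leq\half$. Since $C'(0)=0$, \eqref{Mean} and \eqref{Littlewood} give
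\[
\Sigma(T)\ll TL^{-\delta+\varepsilon}.
\]
This is Corollary \ref{Cor1}.

For Theorem \ref{Thm1} we have $k_0=1$, $\alpha=1/(\pi-2)<1$ and $v=\half$. Thus $J(\half)=\frac14$ and $J'(\half)=1$, so that $J(y)>y/2$ when $y$ is slightly larger than $\half$. Fix such a $y$, and then fix $0<\kappa<1$ so small that $\theta=y/2+\kappa<J(y)$. By Lemma \ref{Lemma3} we also have $\theta<\alpha^2=\delta$. Lemma \ref{Lemma4} with $k=\kappa$ gives
\begin{equation}\label{MaxTail}
\PP(\zeta^*(t)>L^\kappa)\ll L^{-\kappa^2}.
\end{equation}
Inserting these estimates and \eqref{Tail} in Lemma \ref{Lemma5}, we obtain
\[
N_{\mathrm{exc}}(T)\ll TL\big(L^{\theta-\delta+\varepsilon}+L^{-\kappa^2/2}+L^{(\theta-J(y))/2+\varepsilon}\big).
\]
All three exponents are negative for small $\varepsilon$, and Theorem \ref{Thm1} follows.

For Corollary \ref{Cor2}, take $L=(\log Y)^2$ and define $X$ by $L^X=|L(\half,\chi_d)|/\sqrt{\log Y}$. The hypothesis becomes $\E L^{wX}=L^{w^2/4}(C(w)+O_w(L^{-\delta/2}))$. So Proposition \ref{Prop1} applies with a small enough $\alpha$, and \eqref{Tail} shows that $\PP(X=-\infty)\to0$.\hspace*{\fill}$\Box$

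\section{Proof of Theorem \ref{Thm2}}

We assume \eqref{Full} throughout this section, and write its main term as $TF_R(2k)$. Then $F_R(w)=1+O(w^2)$ near $w=0$. In the half-plane $\Re w>-3$ the only possible singularity of $F_R$ is a simple pole at $w=-1$. Since $G(z)\sim z$ and $G(z-1)\sim-z^2$ as $z\to0$, we have $g_{-1}=-\frac14$. Also $a_{-1}=6/\pi^2$, so that
\begin{equation}\label{MinusTwo}
F_R(-2)=-\frac{3L}{2\pi^2}+O_R(1).
\end{equation}

\begin{lemma}\label{Lemma6}
Let $\sigma=\min(1,k_1)$. For all $A,H>0$ there is an $R$ such that $m(w)=F_R(w)+O(L^{-A})$ uniformly for $\Re w=\sigma$ and $|\Im w|\leq H$.
\end{lemma}

\begin{proof}
Consider the rectangle $\sigma/2<\Re w<2k_2$, $|\Im w|<H+1$, slit along $S=[2k_1,2k_2]$. The subharmonic function $u=\ell^{-1}\log|m-F_R|-k_2^2-1$ is negative on the closed rectangle for large $T$, and $\limsup_{T\to\infty}u\leq-R$ at each point of $S$. Let $\omega_w$ be harmonic measure for the slit rectangle. By Harnack's inequality $\omega_w\geq c\,\omega_\sigma$ for all $w$ on the given segment, with $c>0$ independent of $R$. Hence $\sup u\leq c\int_Su\dd\omega_\sigma$, the supremum being taken over the segment. By Fatou's lemma the upper limit of the right-hand side is at most $-cR\,\omega_\sigma(S)$. As $\omega_\sigma(S)>0$, it remains to take $R$ large.
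\end{proof}

Let $Z(z)=\chi(\half+\ii z)^{-1/2}\zeta(\half+\ii z)$ be Hardy's function, where $\zeta(s)=\chi(s)\zeta(1-s)$, and put
\[
V_\pm(\lambda)=\E\log|Z(t)^2\pm\lambda^2|.
\]
We write $\langle\,\cdot\,\rangle$ for the average over $\lambda$ when $\log\lambda$ is Gaussian with mean $-A\ell$ and variance $\ell$.

\begin{lemma}\label{Lemma7}
For each fixed $A\geq4$ we have $\langle V_+\rangle\ll L^{1-3A/4}$ and $\langle V_-\rangle\sim\frac3{2\pi^2}L^{3-2A}$.
\end{lemma}

\begin{proof}
For $0<\Re w<2$ the integrals $K_\pm(w)=\int_0^\infty\log|1\pm u^2|\,u^{-w-1}\dd u$ converge absolutely, and
\[
K_+(w)=\frac\pi{w\sin(\pi w/2)},\qquad K_-(w)=\frac\pi w\cot\frac{\pi w}2.
\]
Since $\langle\lambda^{-w}\rangle=L^{Aw+w^2/2}$, Mellin inversion gives
\[
\langle V_\pm\rangle=-2A\ell+\frac1{2\pi\ii}\int_{(\sigma)}K_\pm(w)m(w)L^{Aw+w^2/2}\dd w.
\]
We truncate the integral at a large constant height $H$, and then use Lemma \ref{Lemma6} to replace $m$ by $F_R$. This costs $O(L^{-3A})$. Now we move the path to the left, and the horizontal segments again contribute $O(L^{-3A})$. As $K_\pm(w)=2/w^2+O(1)$, the residue at $w=0$ is $2A\ell$, which cancels the first term.

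For $V_+$ we stop at $\Re w=-\frac34$, and this gives the stated bound. For $V_-$ we continue to $\Re w=-\frac52$, where the integral is $O(L^{75/16-5A/2})=o(L^{3-2A})$. There is no pole at $w=-1$, because $K_-(-1)=0$. The residue at $w=-2$ is $-F_R(-2)L^{2-2A}$, and \eqref{MinusTwo} completes the proof.
\end{proof}

The first assertion of Theorem \ref{Thm2} follows quickly. By \eqref{Littlewood},
\[
V_+(\lambda)=\frac{2\pi\Sigma(T)}T+\E\log\Big(1+\frac{\lambda^2}{Z(t)^2}\Big)+O\Big(\frac LT\Big).
\]
Both main terms are non-negative, and $\lambda\geq L^{-A}$ with probability $\half$. So Lemma \ref{Lemma7} shows that $\Sigma(T)/T$ and $\PP(X\leq-A)$ are both $O(L^{1-3A/4})$. We apply Lemma \ref{Lemma5} with $y=A$ and $\kappa=A/8$, using Lemma \ref{Lemma4} with $k=1$. The result is $N_{\mathrm{exc}}(T)\ll TL^{2-A/16}$, and $A$ is arbitrary.

For the rest of the paper we assume the Riemann Hypothesis. Let $N(t)$ be the number of zeros with $0<\gamma\leq t$. The next lemma relates $V_-$ to the gaps between zeros.

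\begin{lemma}\label{Lemma8}
Uniformly for $0<\lambda\leq\sqrt T$,
\begin{equation}\label{Nonreal}
TV_-(\lambda)=2\pi\sum\Im z+O(L),
\end{equation}
where the sum runs over the solutions of $Z(z)^2=\lambda^2$ with $T<\Re z\leq2T$ and $0<\Im z<2$. These solutions are simple, and each lies on one of a family of disjoint curves $\Gamma_n=\{x_n(y)+\ii y:0<y\leq2\}$ with the following properties.
\begin{enumerate}
\item[(i)] We have $N(x_n(y))=n+O(L)$. Along $\Gamma_n$ the function $Z$ is real, and $|Z|$ increases strictly with $y$, to a value $\asymp T$.
\item[(ii)] If $\gamma_n<\gamma_{n+1}$, then on $\Gamma_n$ we have $|Z|>\max_{\gamma_n\leq t\leq\gamma_{n+1}}|Z(t)|$.
\item[(iii)] If $\gamma_{n+1}-\gamma_n\leq y\leq L^{-3}$, then $x_n(y)=\gamma_n+O(Ly)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Littlewood's lemma to $\zeta(s)^2-\lambda^2\chi(s)$ in the rectangle $\half\leq\Re s\leq\frac52$, $T\leq\Im s\leq2T$. On the left edge this function has modulus $|Z(t)^2-\lambda^2|$. On the right edge it equals $\zeta(s)^2(1+O(1/T))$, so that edge contributes $O(1)$. The horizontal edges contribute $O(L)$ by \cite[\S9.4]{Ti}. Since $Z(\bar z)=\overline{Z(z)}$, we obtain \eqref{Nonreal}.

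Let $z=x+\ii y$ with $x\asymp T$ and $0<y\leq2$. The Hadamard product and Stirling's formula give
\[
\Im\frac{Z'}Z(z)=-\sum_\gamma\frac y{|z-\gamma|^2}+O\Big(\frac y{T^2}\Big)<0,\qquad
\frac{Z'}Z(z)=\sum_{|\gamma-x|\leq1}\frac1{z-\gamma}+O(L).
\]
Choose the branch of the argument with $\arg Z(x+\ii0)=-\pi N(x)$. When $x$ is not an ordinate, integrating the second formula vertically gives
\begin{equation}\label{Arg}
\arg Z(x+\ii y)=-\pi N(x)+\sum_{|\gamma-x|\leq1}\arctan\frac y{x-\gamma}+O(Ly),
\end{equation}
where the sum has $O(L)$ terms. By the first formula $Z'(z)\neq0$, and $\arg Z(x+\ii y)$ is strictly decreasing in $x$. Define $x_n(y)$ by $\arg Z(x_n(y)+\ii y)=-\pi n$. Then $Z$ is real precisely on the curves $\Gamma_n$. Along such a curve the derivative of $\log|Z|$ with respect to $y$ is $|Z'/Z|^2/(-\Im Z'/Z)>0$, and $|Z(x+2\ii)|\asymp T$ by the functional equation. With \eqref{Arg} this proves (i).

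If $\gamma_n<\gamma_{n+1}$, then $Z'/Z$ is strictly decreasing between these ordinates, and it vanishes at the point $t_n$ where $|Z|$ is largest. For fixed $x\neq t_n$ in the gap, $\arg Z(x+\ii y)+\pi n\sim y\,(Z'/Z)(x)$ as $y\to0$. Hence $x_n(y)\to t_n$, and (ii) follows from (i).

For (iii), apply \eqref{Arg} at a point $x$ with $DLy\leq x-\gamma_{n+1}\leq2DLy$, where $D$ is a large constant. Each index $j$ with $n<j\leq N(x)$ contributes at most $-\pi+\pi/2$ to $\arg Z(x+\ii y)+\pi n$, and there is at least one such $j$. The indices $j\leq n$ contribute $O(1/D)$ in all, and the indices $j>N(x)$ contribute negatively. So $\arg Z(x+\ii y)<-\pi n$, that is, $x_n(y)<x$. The lower bound for $x_n(y)$ is symmetric.
\end{proof}

\noindent\textbf{Proof of \eqref{Repulsion}.} Put $y=L^{-B}$, $\kappa=\sqrt{6B}$ and $A=2B-\kappa-5$, so that $A\geq4$. On the Riemann Hypothesis \eqref{MaxTail} holds for every fixed $\kappa$. By \eqref{Count} we may therefore discard the $O(TL^{1-3B})$ indices $n$ for which $|\zeta(s)|>L^\kappa$ somewhere in the disc $|s-\half-\ii\gamma_n|\leq1/L$.

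Let $R$ be the number of remaining $n$ with $T<\gamma_n\leq2T$ and $\gamma_{n+1}-\gamma_n\leq y$. For each of them we divide out the zeros at $\gamma_n$ and $\gamma_{n+1}$, as in \eqref{Double}. By (iii),
\[
Z(x_n(y)+\ii y)\ll L^{\kappa+2}(Ly)^2=L^{-A-1}.
\]
By (i), for every $\lambda\in[L^{-A},1]$ the curve $\Gamma_n$ then carries a solution of $Z(z)^2=\lambda^2$ with $\Im z\geq y$. All but $O(L)$ of these solutions are counted in \eqref{Nonreal}. This range of $\lambda$ has probability $\half+o(1)$, and $V_-(\lambda)\geq-O(L/T)$ for all $\lambda>0$ (trivially so if $\lambda>\sqrt T$). Lemma \ref{Lemma7} now gives $Ry\ll TL^{3-2A}$. Thus $R\ll TL^{-3B+2\kappa+13}$, and $2\kappa<5\sqrt B$.\hspace*{\fill}$\Box$\medskip

\noindent\textbf{Proof of \eqref{Small}.} Suppose, for a contradiction, that there is a $d>0$ such that for all large $T$ the ordinates in $[T/2,3T]$ are at least $d/L$ apart. Let $\mathcal T$ be the set of $t\in[T,2T]$ at distance at least $d/(4L)$ from every ordinate. We claim that for each fixed $y$ which is large in terms of $d$,
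\begin{equation}\label{Thin}
\PP(t\in\mathcal T,\ X\leq-y)\ll L^{-10y}.
\end{equation}

Let $q\asymp\ell$ be an integer, $x=T^{1/(2q)}$ and $h=1/\log x=2q/L$. The identities in \cite[\S2]{So} give
\begin{align*}
\log|\zeta(\half+\ii t)|={}&\Re\sum_{2\leq n\leq x}\frac{\Lambda(n)}{n^{1/2+h+\ii t}\log n}\frac{\log(x/n)}{\log x}
-\frac12\sum_\gamma\log\Big(1+\frac{h^2}{(t-\gamma)^2}\Big)\\
&+O\Big(hL+\sum_\gamma\frac{h^2}{h^2+(t-\gamma)^2}\Big).
\end{align*}
For $t\in\mathcal T$ the separation of the ordinates shows that both sums over $\gamma$ are $O_d(q)$. The prime powers $p^j$ with $j\geq2$ contribute $O(\ell)$. Take $q=\lfloor cy\ell\rfloor$, with $c>0$ small in terms of $d$. If $y$ is large, $t\in\mathcal T$ and $X\leq-y$, then the sum over the primes must have modulus at least $y\ell/2$. Its $2q$-th moment is $\ll q!\,(\sum_{p\leq x}1/p)^q\leq(2q\ell)^q$ by \cite[Lemma 3]{So}. Hence the probability in \eqref{Thin} is $\ll(8c/y)^q$, which proves the claim.

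Now let $\lambda\leq L^{-A/2}$, where $A$ is large. By (i), each curve $\Gamma_n$ contributes at most $2$ to the sum in \eqref{Nonreal}. By (ii), it contributes only if $|Z|<\lambda$ throughout $[\gamma_n,\gamma_{n+1}]$. Apart from $O(L)$ indices $n$, the middle half of this interval lies in $\mathcal T$, and it has length at least $d/(2L)$. So \eqref{Thin} with $y=A/2$ gives $V_-(\lambda)\ll L^{1-5A}$. For $\lambda>L^{-A/2}$ we use the trivial bound $V_-(\lambda)\leq O(L)+2\log(1+\lambda)$ and the Gaussian tail of $\log\lambda$. Altogether
\[
\langle V_-\rangle\ll L^{1-5A}+L^{1-A^2/8}.
\]
For large $A$ this contradicts the asymptotic formula of Lemma \ref{Lemma7}.\hspace*{\fill}$\Box$

\end{document}
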